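\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\op}[1]{\lVert #1\rVert_{\rm op}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Reff}{Reff}

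\title{Optimal Sparsifiers by a Weighted Discrepancy Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strengthen the deterministic matrix partial coloring theorem of Lau, Wang and Zhou [SOSA~25] to a dimension-free theorem for rectangular matrices, whose hypothesis needs to hold only on the subspace of allowed colorings.
We then obtain optimal bounds for the three sparsification problems in which their framework lost logarithmic factors.
Every weighted directed graph on $n$ vertices has an $\eps$-singular-value sparsifier with $O(n/\eps^2)$ edges.
Every weighted undirected graph has an $\eps$-resistance sparsifier with $O(n/\eps)$ edges, and a graphical $\eps$-spectral sketch for any $k$ test vectors with $O\big(\frac n\eps\sqrt{\log(2+\eps k/n)}\big)$ edges.
All three are constructed in deterministic polynomial time.
\end{abstract}

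\section{Introduction}

This work determines how sparse a graph can be made under several notions of spectral approximation, using discrepancy methods.
We begin with these notions and the best known bounds for them, and then describe the partial coloring theorems behind those bounds.

\subsubsection*{Spectral Sparsification}

A reweighted subgraph $\tilde G$ of an undirected graph $G$ is an $\eps$-spectral sparsifier~\cite{ST11} if $(1-\eps)L_G\preceq L_{\tilde G}\preceq(1+\eps)L_G$.
Batson, Spielman and Srivastava~\cite{BSS12} showed that $O(n/\eps^2)$ edges suffice, and that this is optimal.

For directed graphs there are three increasingly strong notions: standard approximation~\cite{CKP17}, unit-circle (UC) approximation~\cite{AKM20}, and singular-value (SV) approximation~\cite{APP23}.
The last is preserved under products of random walk matrices.
Lau, Wang and Zhou~\cite{LWZ25} constructed SV sparsifiers with $O(n\log^5n/\eps^2)$ edges deterministically.
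Anand~\cite{Ana26} recently proved the bound $O(n\log n/\eps^2+n\log(2U))$, where $U$ is the ratio of the largest to the smallest weight, and gave a randomized nearly linear time algorithm for unweighted graphs.
For the weakest notion, Peng, Sachdeva, Zhang and Zhao~\cite{PSZZ26} proved that Eulerian graphs have standard sparsifiers with $O(n/\eps^2)$ edges, improving on~\cite{JSS25}.

Weaker guarantees allow a better dependence on $\eps$.
A resistance sparsifier~\cite{DKW15} preserves all pairwise effective resistances, and a spectral sketch~\cite{ACK16} preserves the Laplacian quadratic form on vectors fixed in advance.
Chu et al.~\cite{CGP23} showed that $n\operatorname{polylog}(n)/\eps$ edges suffice for both; see also~\cite{JSS25}.
The smallest bounds we know of are those of~\cite{LWZ25} for unweighted graphs: $O(n\log^{3.5}n/\eps)$ edges for resistances, and $O\big(n\log^3n\cdot\sqrt{\log(2+k/n)}/\eps\big)$ edges for $k$ test vectors.

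\subsubsection*{Matrix Partial Coloring}

Reis and Rothvoss~\cite{RR20} derived linear-sized spectral sparsifiers from the following statement.
If $A_1,\dots,A_m$ are symmetric $n\times n$ matrices with $\sum_i|A_i|\preceq I$, then some $x\in[-1,1]^m$ with $\Omega(m)$ coordinates in $\{\pm1\}$ has $\op{\sum_ix(i)A_i}=O(\sqrt{n/m})$.
Linear constraints on $x$ were added in~\cite{JRT24}.
The main theorem of~\cite{LWZ25} finds such an $x$ deterministically, with discrepancy $16\sqrt{n/m}$, in any subspace of dimension at least $\frac45m$.
Its proof extends a walk of Pesenti and Vladu~\cite{PV23} from vectors to matrices.

\subsubsection*{Motivations}

The hypothesis $\sum_i|A_i|\preceq I$ is natural for undirected edges.
For directed edges it is verified in~\cite{LWZ25} only on expanders, and the required expander decomposition costs logarithmic factors.
The bounds of~\cite{Ana26,PSZZ26} use instead the Gaussian small-ball estimate with which Akbas and Sra~\cite{AS26} proved the Matrix Spencer conjecture (see also~\cite{BK26,Kat26}).
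That estimate is a much deeper tool, and the colorings obtained from it are found by randomized algorithms.
We show that the elementary deterministic walk reaches the optimal bounds once its potential function is weighted.

\subsection{Our Results}

Throughout, $0<\eps<1$ and edge weights are arbitrary positive reals.
Running times count arithmetic operations, with eigendecompositions and one-dimensional convex minimization treated as exact.

\subsubsection*{Matrix Partial Coloring}

We replace the hypothesis $\sum_i|A_i|\preceq I$ by the existence of a cheap factorization.

\begin{definition}[Factorization]\label{d:fact}
Let $\cH\subseteq\R^m$ be a subspace and let $A:\cH\to\R^{n_1\times n_2}$ be linear.
A \emph{factorization} of $A$ is a finite list of triples $(r_j,\alpha_j,\beta_j)\in\R^m\times\R^{n_1}\times\R^{n_2}$ such that
\[
A(y)=\sum_j\inner{r_j}{y}\,\alpha_j\beta_j^\top\quad\text{for all }y\in\cH,
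\qquad\text{and}\qquad
\sum_j\alpha_j\alpha_j^\top\preceq I .
\]
Its \emph{cost} is $\sum_j\norm{r_j}^2\norm{\beta_j}^2$.
\end{definition}

\begin{theorem}[Dimension-Free Matrix Partial Coloring]\label{t:main}
Suppose we are given factorizations of $y\mapsto A(y)$ and of $y\mapsto A(y)^\top$ on $\cH\subseteq\R^m$, each of cost at most $\tau$, and an integer $1\le k<\dim\cH$.
Then in deterministic polynomial time one can find $x\in\cH\cap[-1,1]^m$ with
\[
|\{i:x(i)=\pm1\}|\ge\dim\cH-k
\qquad\text{and}\qquad
\op{A(x)}\le\frac{6\sqrt{\tau m}}{k}.
\]
\end{theorem}

If $\sum_i|A_i|\preceq I_n$, then eigendecompositions of the $A_i$ give a factorization of cost $\sum_i\tr|A_i|\le n$.
Taking $k=\lceil m/2\rceil$ recovers the main theorem of~\cite{LWZ25}, with $12$ in place of $16$ and with the trace in place of the dimension.
The map $y\mapsto\diag(Ky)$ has a factorization of cost $\norm K_F^2$, so the theorem also contains the classical partial coloring bound for the Koml\'os problem~\cite{Spe85}.
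Our applications use three further freedoms: the two factors may differ, the $r_j$ need not be coordinate vectors, and the identity is required only on $\cH$.

\subsubsection*{Stronger Notions of Spectral Sparsification}

\begin{theorem}[Linear-Sized SV Sparsifiers]\label{t:sv}
Every weighted directed graph on $n$ vertices has a reweighted subgraph with $O(n/\eps^2)$ edges that is an $\eps$-SV approximation of it.
Such a subgraph can be found in deterministic polynomial time.
\end{theorem}

This removes both logarithms from the bound of~\cite{Ana26}, and matches the lower bound $\frac12\min\{n^2,n/\eps^2\}$ proved there.
SV approximation implies UC and standard approximation~\cite{APP23}.
Hence Eulerian graphs have linear-sized UC sparsifiers, and sparsifiers of the size obtained in~\cite{PSZZ26} can be constructed deterministically.

\subsubsection*{Graphical Spectral Sketches and Effective Resistance Sparsifiers}

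Our sketches need no graph structure.
The graphical case of the next theorem is the one where the $A_i$ are the Laplacians of the edges.

\begin{theorem}[Optimal Spectral Sketches]\label{t:sketch}
Let $A_1,\dots,A_m\in\R^{n\times n}$ be positive semidefinite.
Say that $s\in\R^m_{\ge0}$ \emph{preserves} $z\in\R^n$ if $\sum_is(i)\,z^\top A_iz$ is within a factor $1\pm\eps$ of $\sum_iz^\top A_iz$.
\begin{enumerate}
\item Given a finite set $\K\subseteq\R^n$, a deterministic polynomial time algorithm finds $s$ that preserves every $z\in\K$ and has $O\big(\frac n\eps\sqrt{\log(2+\eps|\K|/n)}\big)$ nonzero entries.
\item Given $0<\delta<1$, a randomized polynomial time algorithm finds $s$ that preserves each fixed $z$ with probability at least $1-\delta$ and has $O\big(\frac n\eps\sqrt{\log(2/\delta)}\big)$ nonzero entries.
\end{enumerate}
\end{theorem}

For $\eps\le\frac14$, $n\ge1/\eps^2$ and $|\K|\ge2n/\eps$, the smaller of the first bound and the bound $O(n/\eps^2)$ of~\cite{BSS12} is optimal, already for unweighted graphs (Proposition~\ref{p:sketch-lb}).

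Resistances involve $\binom n2$ test vectors, so a reduction to sketching must lose a factor $\sqrt{\log n}$ if it ignores their structure.
We avoid this loss.

\begin{theorem}[Optimal Resistance Sparsifiers]\label{t:res}
Given a connected weighted undirected graph $G$ on $n$ vertices, a deterministic polynomial time algorithm finds a reweighted subgraph $\tilde G$ with $O(n/\eps)$ edges such that
\[
(1-\eps)\Reff_G(u,v)\le\Reff_{\tilde G}(u,v)\le(1+\eps)\Reff_G(u,v)\qquad\text{for all vertices }u,v.
\]
Moreover, $\tilde G$ has the same weighted degrees as $G$ and is a $\sqrt\eps$-spectral sparsifier of $G$.
\end{theorem}

The complete graph requires $\Omega(\min\{n^2,n/\eps\})$ edges (Proposition~\ref{p:res-lb}).
The same proof improves the dimension $O(N/\eps^2)$ in a theorem of Newman and Rabinovich~\cite{NR13}.

\begin{corollary}\label{c:l1}
Every $N$-point subset of $\ell_1$ embeds with distortion $1+\eps$ into $\ell_1^{d}$ with $d=O(N/\eps)$.
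\end{corollary}

\subsection{Technical Overview}

The walk for Theorem~\ref{t:main} follows~\cite{PV23,LWZ25}, but we insert a weight matrix $W$ into the barrier function of~\cite{BSS12}.
For symmetric $A$ the potential is
\[
\Phi(x)=\min_{\mu>\lambda_{\max}(A(x))}\ \mu+\tr\big(W(\mu I-A(x))^{-1}\big).
\]
If $R$ is the resolvent at the minimizer, then $M=RWR$ has trace one, and the second order change in direction $y$ is governed by $\norm{M^{1/2}A(y)R^{1/2}}_F^2$.
We pair $M$ with the left factors $\alpha_j$ and $R$ with the right factors $\beta_j$.
Choosing $W$ proportional to $\sum_j\beta_j\beta_j^\top$ then leaves only a trace to be bounded on the right.

For SV approximation, the left factors are edge vectors, whose outer products sum to the identity after normalization.
The right factors join a vertex to the center of its cluster, so their cost is a sum of effective resistances.
The graph-theoretic ingredients come from earlier work: resistance clustering~\cite{AALO18}, its use in directed sparsification~\cite{JSS25,Ana26}, and the nested partitions of~\cite{PSZZ26}, together with their idea of routing degree imbalances through heavier edges.
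The existence part of Theorem~\ref{t:sv} can plausibly also be obtained by combining~\cite{Ana26,PSZZ26,AS26}.
Our contribution here is an explicit factorization of cost $O(n)$, which gives a deterministic algorithm and does not need~\cite{AS26}.

For sketches, we observe that most normalized summands have Frobenius norm $O(n/m)$.
On a large subspace, every quadratic form is then a linear functional of norm $O(n/m)$.
Restricting to such a subspace is a device from~\cite{BJM23}.

For resistances, we prove that all normalized differences of $N$ Euclidean points lie in the convex hull of a symmetric set of vectors of total squared length $O(N)$.
The construction adapts the superclustering of Elkin and Peleg~\cite{EP04}.
It turns the $\binom n2$ resistance constraints into a Koml\'os-type instance, which Theorem~\ref{t:main} solves together with the spectral constraint.

\section{Background}

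We write $f\lesssim g$ if $f\le Cg$ for an absolute constant $C$.

\subsection{Linear Algebra}

We write $\norm\cdot$ for the Euclidean norm, $\norm\cdot_F$ for the Frobenius norm, $B^\dagger$ for the pseudoinverse, and $\one_v$ for a standard basis vector.
For $B\succeq0$ we put $\norm a_B=\sqrt{a^\top Ba}$.
The set $\conv(\pm\cQ)$ is the convex hull of $\{0\}\cup\cQ\cup-\cQ$.

\begin{fact}\label{f:nuclear}
Let $T(y)=\sum_j\inner{r_j}{y}T_j$ be a matrix-valued linear map on a subspace $\cH$, and suppose $\sum_j\norm{r_j}\norm{T_j}_F\le\nu$.
For every $k>0$, there is an efficiently computable subspace of codimension less than $k$ in $\cH$ on which $\norm{T(y)}_F\le\frac\nu k\norm y$.
\end{fact}

Indeed, the singular values of $T$ sum to at most $\nu$ by the triangle inequality for the nuclear norm, so fewer than $k$ of them exceed $\nu/k$.

\subsection{Spectral Graph Theory}

For an edge $e=uv$ let $b_e=\one_u-\one_v$.
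The Laplacian of a weighted graph is $L=\sum_ew_eb_eb_e^\top$.
For $u,v$ in one component, $\Reff(u,v)=\norm{L^{\dagger/2}(\one_u-\one_v)}^2$.
Resistances do not increase when edges are added or weights are raised.
The \emph{resistance diameter} of a connected graph is $\max_{u,v}\Reff(u,v)$.

\subsection{Spectral Sparsification for Directed Graphs}

Let $A$ be the adjacency matrix of a weighted directed graph, with degree matrices $D_{\rm out}$ and $D_{\rm in}$.
Put $S_{\rm out}=D_{\rm out}-AD_{\rm in}^\dagger A^\top$ and $S_{\rm in}=D_{\rm in}-A^\top D_{\rm out}^\dagger A$.

\begin{definition}[SV Approximation~\cite{APP23}, normalized as in~\cite{LWZ25,Ana26}]
A graph with adjacency matrix $\tilde A$ is an $\eps$-SV approximation if $|a^\top(\tilde A-A)b|\le\eps\norm a_{S_{\rm out}}\norm b_{S_{\rm in}}$ for all $a,b\in\R^n$.
\end{definition}

The \emph{bipartite lift} has a left and a right copy of each vertex, and an undirected edge of weight $A(u,v)$ from the left copy of $u$ to the right copy of $v$.
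The matrices $S_{\rm out}$ and $S_{\rm in}$ are the Schur complements of its Laplacian $L$ onto the two sides.
Hence
\begin{equation}\label{e:schur}
\norm a_{S_{\rm out}}=\min\{\norm{\hat a}_L:\hat a|_{\rm left}=a\},\qquad
\norm b_{S_{\rm in}}=\min\{\norm{\hat b}_L:\hat b|_{\rm right}=b\}.
\end{equation}

\section{Deterministic Matrix Partial Coloring}

This section proves Theorem~\ref{t:main}.
We state the walk in Section~\ref{s:walk}, analyze one step of the potential in Section~\ref{s:potential}, and find good directions in Section~\ref{s:subspace}.

\subsection{The Discrepancy Walk}\label{s:walk}

We may assume $\tau>0$.
Let $N=n_1+n_2$ and
\[
\hat A(y)=\begin{pmatrix}0&A(y)\\A(y)^\top&0\end{pmatrix},
\qquad\text{so that}\qquad \lambda_{\max}(\hat A(y))=\op{\hat A(y)}=\op{A(y)}.
\]
Pad the vectors in the two given factorizations with zeros and take the union of the two lists.
The left factors of the two lists occupy complementary blocks, so the result is a factorization of $\hat A$ of cost at most $2\tau$.
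In this section $(r_j,\alpha_j,\beta_j)$ denotes this factorization, rescaled so that $\norm{r_j}=1$.

The walk uses a matrix $M(x)$ and a subspace $\cU(x)\subseteq\cH$, both defined below.

\begin{framed}
\noindent\textbf{Weighted Discrepancy Walk}
\begin{enumerate}
\item Set $x=0$ and $\delta_0=1/(4\sqrt{Nm})$.
\item \textbf{While} $F=\{i:|x(i)|=1\}$ has fewer than $\dim\cH-k$ elements \textbf{do}
\begin{enumerate}
\item Choose a unit vector $y\in\cU(x)$ that vanishes on $F$ and is orthogonal to $x$.
\item Negate $y$ if necessary so that $\tr(M(x)\hat A(y))\le0$.
\item Set $x\gets x+\delta y$, for the largest $\delta\le\delta_0$ that keeps $x$ in $[-1,1]^m$.
\end{enumerate}
\item \textbf{Return} $x$.
\end{enumerate}
\end{framed}

\subsection{Potential Function}\label{s:potential}

Define
\[
W=\frac m{k^2}\Big(\sum_j\beta_j\beta_j^\top+\frac{\tau}{4N}I\Big),
\qquad
\theta=\sqrt{\tr W}\le\frac{3\sqrt{\tau m}}{2k},
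\]
and for $x\in\cH$ let
\[
\Phi(x)=\min_{\mu>\lambda_{\max}(\hat A(x))}\ \mu+\tr\big(W(\mu I-\hat A(x))^{-1}\big).
\]
Then $\Phi(0)=2\theta$ and $\op{A(x)}\le\Phi(x)$.
Since $W\succ0$, the objective is strictly convex in $\mu$ and tends to infinity at both ends of its domain, so it has a unique minimizer $\mu$.
Put $R=(\mu I-\hat A(x))^{-1}$ and $M=M(x)=RWR$.
The first order condition and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:traces}
\tr M=\tr(WR^2)=1,\qquad \tr(WR)\le\sqrt{\tr W\cdot\tr(WR^2)}=\theta .
\end{equation}

\begin{lemma}[Potential Increase]\label{l:step}
For every unit vector $y\in\cH$ and $0\le\delta\le\delta_0$,
\[
\Phi(x+\delta y)-\Phi(x)\le\delta\tr(M\hat A(y))+2\delta^2\norm{M^{1/2}\hat A(y)R^{1/2}}_F^2 .
\]
\end{lemma}

\begin{proof}
By~\eqref{e:traces} and $k\le m$, we have $\op R^2\le1/\lambda_{\min}(W)\le4Nm/\tau$.
Applying Cauchy--Schwarz to the given factorization of $A$ shows $|a^\top A(y)b|\le\sqrt\tau$ for unit vectors $a,b$, so $\op{\hat A(y)}\le\sqrt\tau$.
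Therefore $B=\delta R^{1/2}\hat A(y)R^{1/2}$ has $\op B\le\frac12$.
It follows that $\mu I-\hat A(x+\delta y)=R^{-1/2}(I-B)R^{-1/2}$ is positive definite, so $\mu$ is feasible in the definition of $\Phi(x+\delta y)$.
Since $(I-B)^{-1}\preceq I+B+2B^2$,
\[
(\mu I-\hat A(x+\delta y))^{-1}\preceq R+\delta R\hat A(y)R+2\delta^2R\hat A(y)R\hat A(y)R .
\]
Taking the trace against $W$ proves the lemma.
\end{proof}

\subsection{Restricted Subspace}\label{s:subspace}

\begin{lemma}[Good Directions]\label{l:good}
There is an efficiently computable subspace $\cU(x)$ of codimension at most $k-1$ in $\cH$ on which $\norm{M^{1/2}\hat A(y)R^{1/2}}_F^2\le\frac\theta m\norm y^2$.
\end{lemma}

\begin{proof}
On $\cH$ we have $M^{1/2}\hat A(y)R^{1/2}=\sum_j\inner{r_j}y(M^{1/2}\alpha_j)(R^{1/2}\beta_j)^\top$.
By Cauchy--Schwarz and~\eqref{e:traces},
\[
\Big(\sum_j\norm{M^{1/2}\alpha_j}\norm{R^{1/2}\beta_j}\Big)^2
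\le\tr\Big(M\sum_j\alpha_j\alpha_j^\top\Big)\tr\Big(R\sum_j\beta_j\beta_j^\top\Big)
\le\frac{k^2}m\tr(RW)\le\frac{k^2\theta}m .
\]
Now apply Fact~\ref{f:nuclear}.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{t:main}}

The vectors allowed in Step 2(a) span a subspace of dimension at least $\dim\cH-(k-1)-|F|-1>0$, so the step can always be carried out.
A step of length $\delta$ increases $\norm x^2$ by $\delta^2$, so the squared step lengths sum to at most $m$.
Each step has length $\delta_0$ or adds an element to $F$.
Hence there are at most $m+16Nm^2$ steps.
By Lemmas~\ref{l:step} and~\ref{l:good}, a step of length $\delta$ increases $\Phi$ by at most $2\delta^2\theta/m$.
The output therefore satisfies
\[
\op{A(x)}\le\Phi(x)\le2\theta+2\theta\le6\sqrt{\tau m}/k. \tag*{\qedsymbol}
\]

We will only use the case $k=\lfloor m/3\rfloor$.

\begin{corollary}\label{c:use}
In the setting of Theorem~\ref{t:main}, if $m\ge3$ and $\dim\cH\ge\frac23m$, then one can find $x\in\cH\cap[-1,1]^m$ with at least $m/3$ coordinates in $\{\pm1\}$ and $\op{A(x)}\lesssim\sqrt{\tau/m}$.
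\end{corollary}

\section{From Matrix Partial Coloring to SV Sparsification}

We recall the reduction from sparsification to partial coloring in Section~\ref{s:rounds}.
We then partition the graph in Section~\ref{s:nested} and build the factorization in Section~\ref{s:factor}.

\subsection{Repeated Partial Coloring}\label{s:rounds}

All our sparsifiers are produced by the following loop of Reis and Rothvoss~\cite{RR20}.

\begin{framed}
\noindent\textbf{Repeated Partial Coloring}

\noindent\textbf{Input:} nonnegative weights $w$ and a target size $m_*$.

\noindent\textbf{While} $m=|\supp(w)|>m_*$ \textbf{do}
\begin{enumerate}
\item Find $x\in[-1,1]^{\supp(w)}$ with at least $m/3$ coordinates in $\{\pm1\}$ and with small error relative to the current weights.
\item Negate $x$ if necessary so that at least $m/6$ coordinates equal $-1$.
\item Set $w_e\gets w_e(1+x(e))$ for all $e\in\supp(w)$.
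\end{enumerate}
\end{framed}

Every error bound below holds for both $x$ and $-x$.
Let $m_t$ be the support size in round $t$.
Counting from $j=0$, the $j$-th round from the end has $m_t\ge(6/5)^jm_*$.
So if $\eta(m)\sqrt m$ is nonincreasing for $m\ge m_*$, then
\begin{equation}\label{e:sum}
\sum_t\eta(m_t)\le\eta(m_*)\sum_{j\ge0}(5/6)^{j/2}\le12\,\eta(m_*).
\end{equation}
If round $t$ changes a nonnegative quantity by a factor in $1\pm\eta(m_t)$ and $12\eta(m_*)\le\eps/2$, then the total change is by a factor in $1\pm\eps$.

\subsection{Nested Resistance Partitions}\label{s:nested}

The partition in this subsection is due to~\cite{PSZZ26}, and the sweep argument goes back to~\cite{AALO18}.
We include a short proof for bounded degrees, which is all that we need.

\begin{lemma}[Sweep Cut]\label{l:sweep}
Let $0<\gamma\le1$, and let $H$ be a connected unweighted graph on $N$ vertices with maximum degree at most $D$ and resistance diameter greater than $42/(\gamma^2D)$.
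Then one can efficiently find a vertex set $S$ with $1\le|S|\le N/2$ and $|\partial S|\le\gamma D|S|^{3/4}$.
\end{lemma}

\begin{proof}
Let $s,t$ attain the diameter and let $\phi=L_H^\dagger(\one_s-\one_t)$.
Order the vertices so that $\phi_1\ge\dots\ge\phi_N$.
Suppose that no prefix or suffix of this order is a valid choice of $S$.

Let $S$ be the prefix of size $i\le N/2$.
The potential drops along the edges leaving $S$ are nonnegative, and their sum is $\sum_{v\in S}(L_H\phi)(v)\le1$.
So at least half of these edges have drop at most $2/|\partial S|\le2/(\gamma Di^{3/4})$.
Those edges reach at least $|\partial S|/(2D)\ge\gamma i^{3/4}/2$ vertices outside $S$.
Hence
\[
\phi_{i'}\ge\phi_i-\frac2{\gamma Di^{3/4}}\qquad\text{for }i'=i+\lceil\gamma i^{3/4}/2\rceil\le N.
\]
Start at $i=1$ and repeat the jump $i\mapsto i'$ until $i>N/2$.
At most $3\cdot2^{h/4}/\gamma$ jumps start in $[2^h,2^{h+1})$, so the total drop is at most $\frac6{\gamma^2D}\sum_{h\ge0}2^{-h/2}\le\frac{21}{\gamma^2D}$.

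Thus more than half of the vertices have potential within $21/(\gamma^2D)$ of $\phi_1$.
By symmetry, the same holds for $\phi_N$.
Some vertex has both properties, so $\Reff(s,t)\le\phi_1-\phi_N\le42/(\gamma^2D)$, a contradiction.
\end{proof}

For a weighted graph, let $t_1$ be the smallest weight, and let $t_{\ell+1}$ be the smallest weight that is at least $2t_\ell$.
An edge has \emph{class} $\ell$ if its weight lies in $[t_\ell,2t_\ell)$.

\begin{lemma}[Nested Partition]\label{l:nested}
Let $m\ge n$, and let $G$ be a weighted graph with $m$ edges, at most $3n$ vertices, and at most $D=\lceil m/n\rceil$ edges at each vertex.
One can efficiently find spanning subgraphs $H_1\supseteq H_2\supseteq\cdots$, one for each class, such that:
\begin{enumerate}
\item every edge of $H_\ell$ has weight at least $t_\ell$;
\item with unit weights, every component of $H_\ell$ has resistance diameter at most $\rho$, where $\rho\lesssim n/m$;
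\item the sets $E_\ell$ of class-$\ell$ edges in $H_\ell$ contain at least $\frac34m$ edges in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=1/200$, $\rho=42/(\gamma^2D)$ and $H_0=G$.
To obtain $H_\ell$ from $H_{\ell-1}$, first drop the edges of class less than $\ell$.
Then, while some component violates the second property, apply Lemma~\ref{l:sweep} to it and delete $\partial S$.

An edge lies in no $E_\ell$ only if it was deleted in such a cut.
Pay for each cut by charging $\gamma D|S|^{-1/4}$ to every vertex of $S$.
Components only shrink, so the successive sets in which a given vertex is charged at least halve in size.
Each vertex therefore pays at most $\gamma D\sum_{h\ge0}2^{-h/4}\le7\gamma D$.
The number of deleted edges is at most $21\gamma Dn\le42\gamma m\le m/4$.
\end{proof}

\subsection{Singular Value Sparsification for Directed Graphs}\label{s:factor}

Let $G$ be a weighted bipartite graph with edge set $E$ and Laplacian $L$.
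We write edges as $e=uv$ with $u$ on the left.
For $y\in\R^E$ define
\[
\Delta(y)=\sum_{e=uv}y(e)\,w_e\,\one_u\one_v^\top .
\]

\begin{lemma}[One Round]\label{l:sv-round}
Suppose $G$ has $n$ vertices and $m\ge36n$ edges.
In deterministic polynomial time one can find $x\in[-1,1]^E$ with at least $m/3$ coordinates in $\{\pm1\}$ such that
\begin{equation}\label{e:bilinear}
|a^\top\Delta(x)b|\lesssim\sqrt{n/m}\,\norm a_L\norm b_L\qquad\text{for all }a,b.
\end{equation}
\end{lemma}

\begin{proof}
Split each vertex into as few copies as possible with at most $D=\lceil m/n\rceil$ edges each.
There are at most $n+2m/D\le3n$ copies in total.
Giving each copy the values of $a$ and $b$ at its original changes neither side of~\eqref{e:bilinear}.
So it suffices to treat the split graph, which we again call $G$.
Apply Lemma~\ref{l:nested} and let
\[
\cH=\Big\{y\in\R^E:\ \supp(y)\subseteq\bigcup\nolimits_\ell E_\ell,\quad\sum\nolimits_{e\ni v}y(e)w_e=0\ \text{ for every vertex }v\Big\}.
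\]
Then $\dim\cH\ge\frac34m-3n\ge\frac23m$.
For $y\in\cH$, the degree constraints and bipartiteness give
\begin{equation}\label{e:circ}
\sum_ey(e)w_eb_e=0\qquad\text{and}\qquad\Delta(y)=\sum_{e=uv}y(e)w_e\,b_e\one_v^\top .
\end{equation}
We will show that $X(y)=L^{\dagger/2}\Delta(y)L^{\dagger/2}$ has a factorization of cost $O(n)$ on $\cH$.

\medskip\noindent\emph{Moving to the centers.}
Choose a center in every component of every $H_\ell$.
For an edge $f\in H_\ell$, let $c_\ell(f)$ be the center of its component.
For $\ell\ge2$ let $g_{\ell,f}=\one_{c_\ell(f)}-\one_{c_{\ell-1}(f)}$, which depends only on the component of $H_\ell$ containing $f$.
For $e=uv\in E_j$ let $h_e=\one_v-\one_{c_j(e)}$, so that
\[
\one_v=h_e+\sum_{\ell=2}^jg_{\ell,e}+\one_{c_1(e)} .
\]
Two vertices in one component of $H_\ell$ have resistance at most $\rho/t_\ell$ in $G$.
Therefore
\begin{equation}\label{e:short}
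\norm{L^{\dagger/2}h_e}^2\le\rho/t_j,\qquad\norm{L^{\dagger/2}g_{\ell,f}}^2\le\rho/t_{\ell-1}.
\end{equation}
Substitute the expansion of $\one_v$ into~\eqref{e:circ}.
The terms with $\one_{c_1(e)}$ cancel, because the first identity in~\eqref{e:circ} holds separately on each component of $H_1$.
Writing $E_{\ge\ell}$ and $E_{<\ell}$ for the corresponding unions of the $E_j$, we get
\begin{equation}\label{e:expand}
\Delta(y)=\sum_{e\in E_{\ge1}}y(e)w_e\,b_eh_e^\top+\sum_{\ell\ge2}\ \sum_{e\in E_{\ge\ell}}y(e)w_e\,b_eg_{\ell,e}^\top .
\end{equation}

\medskip\noindent\emph{Rerouting the second sum.}
Let $L_\ell=\sum_{f\in H_\ell}b_fb_f^\top$ be the unit-weight Laplacian of $H_\ell$.
By~\eqref{e:circ},
\[
z_\ell:=\sum_{e\in E_{\ge\ell}}y(e)w_eb_e=-\sum_{e\in E_{<\ell}}y(e)w_eb_e .
\]
The first expression shows that $z_\ell$ lies in the range of $L_\ell$.
Using the second, we obtain
\[
z_\ell=L_\ell L_\ell^\dagger z_\ell=\sum_{f\in H_\ell}\inner{r_{\ell,f}}y\,b_f,
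\qquad\text{where}\quad
r_{\ell,f}(e)=\begin{cases}-w_e\,b_f^\top L_\ell^\dagger b_e&\text{if }e\in E_{<\ell},\\0&\text{otherwise.}\end{cases}
\]
This expansion of $z_\ell$ and the defining one both use only edges of $H_\ell$, so they agree on each component of $H_\ell$.
As $g_{\ell,f}$ is constant on a component, \eqref{e:expand} becomes
\begin{equation}\label{e:final}
\Delta(y)=\sum_{e\in E_{\ge1}}y(e)w_e\,b_eh_e^\top+\sum_{\ell\ge2}\sum_{f\in H_\ell}\inner{r_{\ell,f}}y\,b_fg_{\ell,f}^\top .
\end{equation}
For any vertex $u$, the vector $L_\ell^{\dagger/2}\one_u$ is the average of $L_\ell^{\dagger/2}(\one_u-\one_{u'})$ over all $u'$ in the component of $u$.
Its norm is thus at most $\sqrt\rho$.
Hence for $e\in E_{<\ell}$,
\begin{equation}\label{e:energy}
\sum_{f\in H_\ell}r_{\ell,f}(e)^2=w_e^2\,b_e^\top L_\ell^\dagger b_e\le4\rho w_e^2 .
\end{equation}

\medskip\noindent\emph{The factorization.}
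By~\eqref{e:final}, $X(y)$ is represented by the triples
\[
\Big(\one_e,\ \sqrt{w_e/3}\,L^{\dagger/2}b_e,\ \sqrt{3w_e}\,L^{\dagger/2}h_e\Big)
\qquad\text{and}\qquad
\Big(r_{\ell,f},\ \sqrt{t_\ell/3}\,L^{\dagger/2}b_f,\ \sqrt{3/t_\ell}\,L^{\dagger/2}g_{\ell,f}\Big).
\]
The thresholds grow geometrically, so $\sum_{\ell:f\in H_\ell}t_\ell\le2w_f$ for every edge $f$.
The outer products of the left factors therefore sum to at most $(\frac13+\frac23)L^{\dagger/2}LL^{\dagger/2}\preceq I$.
By~\eqref{e:short}, each triple of the first kind costs at most $6\rho$.
By~\eqref{e:short} and~\eqref{e:energy}, the triples of the second kind cost at most
\[
\sum_j\sum_{e\in E_j}\sum_{\ell>j}4\rho w_e^2\cdot\frac{3\rho}{t_\ell t_{\ell-1}}
\le\sum_j\sum_{e\in E_j}12\rho^2\cdot4t_j^2\cdot\frac2{3t_j^2}\le32\rho^2m .
\]
The total cost is at most $(6\rho+32\rho^2)m\lesssim n$.

Exchanging the two sides of $G$ transposes $\Delta(y)$ and leaves $\cH$ unchanged, so $X(y)^\top$ also has a factorization of cost $O(n)$.
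Corollary~\ref{c:use} gives $x\in\cH$ with $\op{X(x)}\lesssim\sqrt{n/m}$.
All the vectors $b_f,h_e,g_{\ell,f}$ lie in the range of $L$, so $\Delta(x)=L^{1/2}X(x)L^{1/2}$ by~\eqref{e:final}.
This proves~\eqref{e:bilinear}.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{t:sv}}

Run repeated partial coloring on the bipartite lift, using Lemma~\ref{l:sv-round} and $m_*=Cn/\eps^2$.
Let $L^{(t)}$ be the Laplacian at the start of round $t$, with $L^{(1)}=L$.
Let $\Delta_t$ be the update in that round and $\eta_t\lesssim\sqrt{n/m_t}$ its error in~\eqref{e:bilinear}.
By~\eqref{e:sum}, $\eta:=\sum_t\eta_t\le\eps/3$ when $C$ is large enough.

Each round preserves the weighted degrees, so $L^{(t+1)}=L^{(t)}-\Delta_t-\Delta_t^\top\preceq(1+2\eta_t)L^{(t)}$.
Hence $L^{(t)}\preceq e^{2\eta}L$ for all $t$.
Let $\hat a$ extend a vector $a$ on the left side and let $\hat b$ extend a vector $b$ on the right side.
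Then
\[
|a^\top(\tilde A-A)b|=\Big|\sum_t\hat a^\top\Delta_t\hat b\Big|\le\eta e^{2\eta}\norm{\hat a}_L\norm{\hat b}_L\le\eps\norm{\hat a}_L\norm{\hat b}_L .
\]
Minimizing over the extensions and using~\eqref{e:schur} completes the proof. \qed

\section{Graphical Spectral Sketch and Resistance Sparsifier}

We prove Theorem~\ref{t:sketch} in Section~\ref{s:sketch}, and Theorem~\ref{t:res} and Corollary~\ref{c:l1} in Section~\ref{s:res}.
Both proofs use repeated partial coloring, now with error of order $n/m$ per round.

\subsection{Graphical Spectral Sketch}\label{s:sketch}

We use two published results on vector discrepancy.

\begin{theorem}[Levy, Ramadas and Rothvoss {\cite[Theorem 1]{LRR17}}]\label{t:lrr}
Given unit vectors $a_j\in\R^m$ and numbers $\lambda_j\ge0$ with $\sum_je^{-\lambda_j^2/16}\le m/32$, a deterministic polynomial time algorithm finds $x\in[-1,1]^m$ with at least $m/2$ coordinates in $\{\pm1\}$ and $\inner{a_j}x\le8\lambda_j$ for all $j$.
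\end{theorem}

\begin{theorem}[Gram--Schmidt Walk~\cite{BDGL19}]\label{t:gs}
Given vectors $a_i$ of norm at most one, a randomized polynomial time algorithm finds signs $x(i)\in\{\pm1\}$ such that $\Pr\big[|\inner\xi{\sum_ix(i)a_i}|\ge\lambda\big]\le2e^{-\lambda^2/80}$ for every unit vector $\xi$ and every $\lambda>0$.
\end{theorem}

\subsubsection*{Proof of Theorem~\ref{t:sketch}}

Consider a round with $m$ surviving matrices.
Absorb the current weights into the $A_i$, and let $P=\sum_iA_i$.
Put $\bar A_i=P^{\dagger/2}A_iP^{\dagger/2}$ and $\bar A(y)=\sum_iy(i)\bar A_i$.
Since the $\bar A_i$ are positive semidefinite,
\begin{equation}\label{e:frob}
\sum_i\norm{\bar A_i}_F\le\sum_i\tr\bar A_i\le n .
\end{equation}
A vector $z$ with $z^\top Pz=0$ is preserved by every reweighting.
For any other $z$, a coloring $x$ multiplies $z^\top Pz$ by $1+\inner{\Xi_z}{\bar A(x)}$, where $\Xi_z=P^{1/2}zz^\top P^{1/2}/(z^\top Pz)$ has Frobenius norm one.

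For the first part, \eqref{e:frob} and Fact~\ref{f:nuclear} give a subspace $\cH\subseteq\R^m$ of codimension less than $m/128$ on which $\norm{\bar A(y)}_F\le\frac{128n}m\norm y$.
On $\cH$ we can thus write $\inner{\Xi_z}{\bar A(y)}=\inner{a_z}y$ with $\norm{a_z}\le128n/m$.
Apply Theorem~\ref{t:lrr} to two families of vectors:
\begin{itemize}
\item an orthonormal basis of $\cH^\perp$ and its negatives, with $\lambda=0$;
\item the vectors $\pm a_z/\norm{a_z}$ for $z\in\K$ with $a_z\ne0$, with $\lambda=4\sqrt{\log(2+128|\K|/m)}$.
\end{itemize}
Each family contributes at most $m/64$ to the sum in the hypothesis.
We obtain $x\in\cH$ with relative error at most $\eta(m)=C\frac nm\sqrt{\log(2+|\K|/m)}$ on every $z\in\K$.
Now use~\eqref{e:sum} with $m_*=C'\frac n\eps\sqrt{\log(2+\eps|\K|/n)}$ for a large constant $C'$.

For the second part, \eqref{e:frob} shows that at least half of the indices have $\norm{\bar A_i}_F\le2n/m$.
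Sign these matrices by Theorem~\ref{t:gs}, viewing them as vectors, and put $x(i)=0$ elsewhere.
Fix $z$.
Conditioned on the earlier rounds, the relative error exceeds $\eta(m)=C\frac nm\sqrt{\log(12m/(\delta m_*))}$ with probability at most $\delta m_*/(6m)$.
Since $\sum_tm_*/m_t\le6$ always holds, the probability that this happens in some round is at most $\delta$.
Now use~\eqref{e:sum} with $m_*=C'\frac n\eps\sqrt{\log(2/\delta)}$. \qed

\subsection{Effective Resistance Sparsifiers}\label{s:res}

\subsubsection*{A Convex Hull for Pairwise Differences}

\begin{theorem}\label{t:hull}
Given $N$ points in Euclidean space, one can compute in polynomial time a finite set $\cQ$ of vectors with $\sum_{q\in\cQ}\norm q^2\lesssim N$ such that $p-p'\in\norm{p-p'}\cdot\conv(\pm\cQ)$ for every two of the points.
\end{theorem}

We first handle the pairs at a single scale.

\begin{lemma}\label{l:scale}
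Let $\Gamma$ be a graph on $N$ Euclidean points whose edges have length at most $r$.
One can efficiently find $\cQ$ with $\sum_{q\in\cQ}\norm q^2\le528N$ such that $p-p'\in r\conv(\pm\cQ)$ for every edge $pp'$.
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial.
Call a vertex \emph{high} if its degree is at least $200$.
For each edge $pp'$ with an endpoint that is not high, put $(p-p')/r$ in $\cQ$.
These vectors contribute at most $200N$.

Let $Z$ be a maximal set of high vertices with pairwise disjoint closed neighborhoods, so that $|Z|\le N/200$.
Every high vertex $p$ is within two edges of some $z(p)\in Z$.
Put $q_p=4(p-z(p))/r$ in $\cQ$.
These vectors contribute at most $64N$.

Form a graph on $Z$ by joining $z(p)$ and $z(p')$ whenever they are distinct and $pp'$ is an edge between high vertices.
Its edges have length at most $5r$.
Let $\cQ'$ be the set given by induction for this graph, and add $10\cQ'$ to $\cQ$.
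This contributes at most $100\cdot528N/200=264N$, for a total of $528N$.

For an edge $pp'$ between high vertices, $z(p)-z(p')=\frac r2q'$ for some $q'\in\conv(\pm10\cQ')$.
Hence $p-p'=r(\frac14q_p+\frac12q'-\frac14q_{p'})\in r\conv(\pm\cQ)$.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{t:hull}}

We may assume that the points are distinct.
Let $P_h$ be the set of all points when the integer $h$ is sufficiently negative.
In general, let $P_{h+1}$ be a maximal subset of $P_h$ with pairwise distances greater than $2^{h+1}$.
Each point of $P_h$ has a \emph{parent} in $P_{h+1}$, possibly itself, within distance $2^{h+1}$.

Let $\Gamma_h$ join the pairs in $P_h$ at distance at most $6\cdot2^h$, with isolated vertices removed.
Two points of $P_{h+4}$ are more than $16\cdot2^h$ apart, so they are not adjacent in $\Gamma_h$ and have no common neighbor there.
The vertices of $\Gamma_h$ in $P_{h+4}$ can therefore be assigned distinct neighbors in $P_h\setminus P_{h+4}$.
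It follows that
\[
\sum_h|V(\Gamma_h)|\le2\sum_h|P_h\setminus P_{h+4}|\le8N .
\]
Apply Lemma~\ref{l:scale} to each $\Gamma_h$ with $r=6\cdot2^h$, and let $\cQ_0$ be the union of the resulting sets.
Its total squared length is $O(N)$.
Write $\mathcal C=\conv(\pm\cQ_0)$.

Suppose $2^h\le\norm{p-p'}<2^{h+1}$.
Follow parents from $p$ to a point $\bar p\in P_h$.
For $i<h$, the step from $P_i$ to $P_{i+1}$ is either trivial or an edge of $\Gamma_i$.
Summing over $i<h$ gives $\norm{p-\bar p}\le2^{h+1}$ and $p-\bar p\in6\cdot2^h\mathcal C$.
Define $\bar p'$ in the same way.
Then $\norm{\bar p-\bar p'}\le6\cdot2^h$, so $\bar p$ and $\bar p'$ are equal or adjacent in $\Gamma_h$.
Hence $p-p'\in18\cdot2^h\mathcal C\subseteq18\norm{p-p'}\,\mathcal C$, and we take $\cQ=18\cQ_0$.

Only the $O(N^2)$ scales $h$ for which some pairwise distance lies in $(2^h,6\cdot2^h]$ need to be processed, so the construction takes polynomial time. \qed

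\subsubsection*{From Pairwise Differences to a Factorization}

\begin{lemma}\label{l:pairs}
Let $A_1,\dots,A_m\succeq0$ satisfy $\sum_iA_i\preceq I$, write $A(y)=\sum_iy(i)A_i$, and let $N$ points be given.
One can efficiently find a set $J$ of at least $\frac34m$ indices and a linear map $B$ from $\R^J$ to diagonal matrices, with a factorization of cost $O(N^2/m)$, such that
\[
|(p-p')^\top A(y)(p-p')|\le\op{B(y)}\,\norm{p-p'}^2
\]
for all $y$ supported on $J$ and every two of the points.
\end{lemma}

\begin{proof}
Let $Q$ be the matrix whose columns are the vectors from Theorem~\ref{t:hull}.
Then
\[
\sum_i\norm{Q^\top A_iQ}_F\le\sum_i\tr(Q^\top A_iQ)\le\norm Q_F^2\lesssim N .
\]
Let $J$ consist of the indices with $\norm{Q^\top A_iQ}_F\le4\norm Q_F^2/m$, so that $|J|\ge\frac34m$.
Let $B(y)$ be the diagonal matrix that lists the entries of $Q^\top A(y)Q$.
Each entry is a linear functional $\inner{r_j}y$ on $\R^J$.
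The triples $(r_j,\one_j,\one_j)$ form a factorization of cost $\sum_{i\in J}\norm{Q^\top A_iQ}_F^2\lesssim N^2/m$.
Finally, $p-p'=\norm{p-p'}\,Qc$ for some $c$ with $\norm c_1\le1$, and $|c^\top Q^\top A(y)Qc|\le\op{B(y)}$.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{t:res}}

Run repeated partial coloring with $m_*=Cn/\eps$.
Consider a round in which the current graph is connected and has $m$ edges and Laplacian $L$.
Apply Lemma~\ref{l:pairs} to the matrices $A_e=w_eL^{\dagger/2}b_eb_e^\top L^{\dagger/2}$ and the points $p_v=L^{\dagger/2}\one_v$.
Let $\cH$ consist of the vectors $y$ supported on $J$ with $\sum_{e\ni v}y(e)w_e=0$ for all $v$.
Then $\dim\cH\ge\frac34m-n\ge\frac23m$.

The map $A$ has a factorization of cost at most $n$, with $r_e=\one_e$ and $\alpha_e=\beta_e=\sqrt{w_e}L^{\dagger/2}b_e$.
Costs add under direct sums, so the symmetric map
\[
y\mapsto\begin{pmatrix}A(y)&0\\0&\sqrt{m/n}\,B(y)\end{pmatrix}
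\]
has a factorization of cost $O(n)$.
Corollary~\ref{c:use} gives $x\in\cH$ with
\[
\op{A(x)}\lesssim\sqrt{n/m}\qquad\text{and}\qquad\op{B(x)}\lesssim n/m .
\]
Put $X=A(x)$.
For large $C$ we have $\op X\le\frac12$.
The new graph has Laplacian $L^{1/2}(I+X)L^{1/2}$, so it is connected, and the pseudoinverse of its Laplacian is $L^{\dagger/2}(I+X)^{-1}L^{\dagger/2}$.
Let $\xi=(p_u-p_v)/\norm{p_u-p_v}$.
The round multiplies $\Reff(u,v)$ by
\[
\xi^\top(I+X)^{-1}\xi=1-\xi^\top X\xi+\xi^\top X^2(I+X)^{-1}\xi ,
\]
which differs from $1$ by at most $\op{B(x)}+2\op X^2\lesssim n/m$.

For large $C$, \eqref{e:sum} bounds the total relative error by $\eps$ for resistances and by $\sqrt\eps$ for the Laplacian.
The degrees are preserved because $x\in\cH$ in every round. \qed

\subsubsection*{Proof of Corollary~\ref{c:l1}}

Write the metric as a nonnegative combination of cuts, $d(i,j)=\sum_Sw_S\inner{\chi_S}{\one_i-\one_j}^2$, where $\chi_S\in\R^N$ is the indicator vector of $S$.
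Run repeated partial coloring on the weights $w_S$.
In a round with $m$ cuts, let $P=\sum_Sw_S\chi_S\chi_S^\top$.
Apply Lemma~\ref{l:pairs} to the matrices $w_SP^{\dagger/2}\chi_S\chi_S^\top P^{\dagger/2}$ and the points $P^{1/2}\one_i$.
Corollary~\ref{c:use}, applied to $B$ on $\R^J$, gives a coloring that changes every distance by a factor $1\pm O(N/m)$.
By~\eqref{e:sum} we reach $O(N/\eps)$ cuts with distortion $1+\eps$, and each remaining cut supplies one coordinate. \qed

\section*{Concluding Remarks}

The optimal numbers of edges for SV sparsifiers, resistance sparsifiers and graphical sketches (in the stated range) are now known up to constant factors, and deterministic algorithms attain them.
We have not optimized the constants or the running times, and our algorithms are far from nearly linear time.
It would be interesting to reach the same sizes in nearly linear time.

Theorem~\ref{t:main} does not recover the Matrix Spencer theorem~\cite{AS26}, which assumes no factorization.
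We also do not know whether the dependence on $\eps$ in Corollary~\ref{c:l1} is optimal.

\appendix

\section{Lower Bounds}

The two bounds below show that Theorems~\ref{t:sketch} and~\ref{t:res} are tight.
They hold even when the sparsifier need not be a subgraph.
Both are elementary, and we claim no priority for them.

\begin{proposition}\label{p:sketch-lb}
Let $n\ge1/\eps^2$, and let $t$ be an integer with $1\le t\le1/(16\eps^2)$.
There are an unweighted graph $G$ on $n$ vertices and a set $\K$ of at most $2^tn/\eps$ vectors with the following property.
Every weighted graph whose Laplacian quadratic form is within $1\pm\eps$ of that of $G$ on $\K$ has $\Omega(n\sqrt t/\eps)$ edges.
\end{proposition}

\begin{proof}
Let $D$ be the largest multiple of $t$ that is at most $\sqrt t/(4\eps)$.
Since $t\le\sqrt t/(4\eps)$, we have $D\ge\sqrt t/(8\eps)$.
Also $2D\le n$.
Let $G$ consist of $\lfloor n/(2D)\rfloor$ disjoint copies of $K_{D,D}$ and some isolated vertices.
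Divide the right side of each copy into blocks of size $t$.
Let $\K$ contain $\one_u+\sigma/\sqrt t$ for every left vertex $u$, every block $T$ in the same copy, and every $\sigma\in\{\pm1\}^T$.
Then $|\K|\le nD2^t/(2t)\le2^tn/\eps$.

Let $\tilde w$ be the weights of an approximating graph.
The quadratic forms of $G$ at the two vectors $\one_u\pm\sigma/\sqrt t$ sum to $4D$.
Subtracting the two approximation errors gives
\[
\frac4{\sqrt t}\Big|\sum_{v\in T}(\tilde w_{uv}-1)\sigma(v)\Big|\le4\eps D .
\]
Maximizing over $\sigma$ yields $\sum_{v\in T}|\tilde w_{uv}-1|\le\eps D\sqrt t\le t/4$.
So at least three quarters of the edges of $G$ are present, and $G$ has at least $nD/4$ edges.
\end{proof}

The optimality claimed after Theorem~\ref{t:sketch} follows by taking $t=\lfloor\min\{\log_2(\eps k/n),\,1/(16\eps^2)\}\rfloor$, where $k$ is the allowed number of test vectors.

\begin{proposition}\label{p:res-lb}
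Let $\eps\le\frac13$.
If a weighted graph on $n\ge2$ vertices has all effective resistances within $1\pm\eps$ of those of the complete graph, then it has at least $\frac{n(n-1)}{2(1+4\eps n)}$ edges.
\end{proposition}

\begin{proof}
Scale the weights so that all resistances between distinct vertices lie in $[2(1-\eps),2(1+\eps)]$.
Let $m$ be the number of edges, let $d_u$ be the weighted degrees, and let $\Sigma=\sum_ud_u$.
Since $L\one_u=\sum_vw_{uv}(\one_u-\one_v)$,
\[
d_u=(L\one_u)^\top L^\dagger(L\one_u)
=\sum_{v,v'}w_{uv}w_{uv'}\,\frac{\Reff(u,v)+\Reff(u,v')-\Reff(v,v')}2
\ge(1-3\eps)d_u^2+\sum_vw_{uv}^2 .
\]
Here the fraction is at least $1-3\eps$ when $v\ne v'$ and at least $2-3\eps$ when $v=v'$.
Summing over $u$ and applying Cauchy--Schwarz to both terms gives $\Sigma\ge(1-3\eps)\Sigma^2/n+\Sigma^2/(2m)$.
Foster's identity $\sum_{e=uv}w_e\Reff(u,v)=n-1$ gives $\Sigma\ge(n-1)/(1+\eps)$.
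Therefore
\[
\frac1{2m}\le\frac{1+\eps}{n-1}-\frac{1-3\eps}n\le\frac{1+4\eps n}{n(n-1)} . \qedhere
\]
\end{proof}

\end{document}
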